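\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bfE}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Complete Delocalization of Eigenfunctions\\ on Random Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

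\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Weil--Petersson random closed hyperbolic surface of genus $g$, and fix $E_0>0$. We prove that, with probability tending to one, every $L^2$-normalized Laplace eigenfunction with eigenvalue at most $E_0$ satisfies
\[
\|\psi\|_\infty\le (\log g)^C/\sqrt g .
\]
This is optimal up to the power of the logarithm. We also prove that the eigenvalues follow the Plancherel density down to intervals of length $(\log g)^C/g$. Both results come from a local law for the Green's function. The proof carries local resampling over from random regular graphs to moduli space, with a half twist along a long closed geodesic in place of an edge switching.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A random hyperbolic surface of genus $g$ is a closed connected oriented surface $X=\Gamma\backslash\bH$ drawn from moduli space according to the normalized Weil--Petersson volume $\bP$. It has area $4\pi(g-1)$, and for large $g$ it resembles the hyperbolic plane $\bH$ near most points. These surfaces are the continuous counterpart of random regular graphs; see \cite{MN} for a survey. We write $0=\lambda_0<\lambda_1\le\cdots$ for the eigenvalues of the positive Laplacian $\Delta$ on $X$.

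A normalized eigenfunction cannot have sup-norm below $(4\pi(g-1))^{-1/2}$. The sup-norm problem in the volume aspect asks how close this is to the truth. On a random regular graph the analogous lower bound is attained up to a logarithmic factor \cite{BHY,HY}. For Weil--Petersson surfaces, Gilmore, Le Masson, Sahlsten and Thomas \cite{GLST} proved an upper bound of order $(\log g)^{-1/2}$, up to a factor depending on the injectivity radius. Guided by the graph case, they proposed $(\log g)^C/\sqrt g$ as the correct bound for eigenvalues above $1/4$. We prove this bound in every bounded range of energies, including the spectral edge $1/4$.

\begin{theorem}\label{t:deloc}
For every $E_0>0$ there is $C>0$ such that, with probability $1-o(1)$ as $g\to\infty$, every eigenfunction $\psi$ with eigenvalue at most $E_0$ satisfies
\[
\|\psi\|_\infty\le \frac{(\log g)^C}{\sqrt g}\,\|\psi\|_2 .
\]
\end{theorem}

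The same analysis resolves the eigenvalue density almost down to the mean spacing.

\begin{theorem}\label{t:weyl}
There is an absolute constant $c>0$ with the following property. For every $E_0>0$ there is $C>0$ such that, with probability $1-o(1)$, every interval $I\subset[0,E_0]$ satisfies
\[
\Big|\#\{j:\lambda_j\in I\}-(g-1)\int_{I\cap[1/4,\infty)}\tanh\big(\pi\sqrt{\lambda-1/4}\big)\,\rd\lambda\Big|\le(\log g)^C(1+g|I|)^{1-c}.
\]
\end{theorem}

In particular, in a compact subinterval of $(1/4,\infty)$, consecutive eigenvalues are at most $(\log g)^{C'}/g$ apart.

Both theorems follow from an estimate on the Green's function. Write $z=E+\ri\eta=s(1-s)$ with $\eta>0$ and $\Re s>1/2$. Let $G(x,y)$ and $P(x,y)$ be the kernels of $(\Delta-z)^{-1}$ on $X$ and on $\bH$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a radius $R$ put
\begin{equation}\label{e:D}
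P^\sharp(x,y)=\chi(d(x,y)-R)P(x,y),\qquad D(x,y)=G(x,y)-\sum_{h\in\Gamma}P^\sharp(x,hy).
\end{equation}
The singularities cancel, so $D$ is smooth on $X\times X$. We write $\|D\|$ for its sup-norm.

\begin{theorem}\label{t:local}
For every $E_0>0$ there is $K>0$ such that the following holds with probability $1-o(1)$. For every integer $r\in[K\log\log g,\,10^{-10}\log g]$, with $R=100r$, we have
\[
\|D(z)\|\le e^{-r}\qquad\text{for all } |E|\le E_0,\quad e^{R}/g\le\eta\le1 .
\]
\end{theorem}

The range of $\eta$ is optimal up to logarithms. The error terms in Theorems \ref{t:weyl} and \ref{t:local} are not, and we prove nothing about local eigenvalue statistics.

\subsection{Proof ideas}

Our starting point is the work of Huang, McKenzie and Yau \cite{HMY} on random regular graphs, which builds on the local resampling of \cite{BHY,HY}. We take three ideas from \cite{HMY}. The first is to compare the Green's functions before and after a reversible resampling by an exact Woodbury-type formula, expanded around the Green's function of the universal cover. The second is to sort the resulting terms into off-diagonal ones, controlled by the Ward identity, and diagonal ones, attached to a freshly sampled location. The third is to resample repeatedly, gaining a small factor each time.

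\subsubsection{Resampling a surface}

A hyperbolic structure cannot be changed inside a disc, so an edge switching has no literal analogue. Instead we cut $X$ along a random closed geodesic $\gamma$ of length about $(\log g)^4$ and reglue with a half twist. This preserves the Weil--Petersson volume. Because the geodesic flow mixes, antipodal points of $\gamma$ are independent. An observer near $\gamma$ therefore sees the half-plane behind $\gamma$ replaced by an independent one.

By the mean value property, $D(x,y)$ is an average of the waves reaching $x$ through the half-planes at distance $a\approx r$. After a twist, each such wave is an off-diagonal term plus a reflection from the antipodal point. The reflection is independent of $x$, and its contribution depends on $a$ through $e^{-(2s-1)a}$. Away from $s=1/2$ we cancel it by averaging over $a$ with a complex weight. Near $s=1/2$ we expand to second order and obtain a quadratic self-consistent equation.

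\subsubsection{Technical points}

Mixing requires a spectral gap, and a hard condition on $\lambda_1$ is not preserved by twisting. We use a weight that changes very little under a twist. Short geodesics near $x$ do no harm, since we only need the far side of $\gamma$ to be free of them. Finally, we descend in $\eta$ by the three circles theorem, in a logarithmic number of steps. Failure probabilities then stay so small that we may assume the a priori bound on both the original and the twisted surface.

\subsection{Related Work}

Quantum ergodicity in large genus was proved in \cite{LS}, and a weak form of delocalization on random surfaces in \cite{Tho}. Monk \cite{Mon} proved a Weyl law for the Weil--Petersson model with a logarithmic saving. Rudnick \cite{Rud} computed the variance of smooth statistics in windows independent of $g$. The bound $\lambda_1\ge1/4-o(1)$ is due to Anantharaman and Monk \cite{AM}, and a polynomial rate to Hide, Macera and Thomas \cite{HMT}.

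For random covers of a fixed surface, Kim and Tao \cite{KT} obtained small power savings in the Weyl law and in the sup-norm. For arithmetic surfaces of squarefree level and area $V$, Khayutin, Nelson and Steiner \cite{KNS} proved the bound $V^{-1/4+o(1)}$ for Hecke--Maass newforms. We know of no earlier family of closed hyperbolic surfaces for which the exponent $-1/2$ was reached for all eigenfunctions in a fixed energy range.

On graphs, the local law has recently been extended to random lifts \cite{HX}. Our use of mixing to equidistribute closed geodesics follows Margulis \cite{Mar}. That geodesics of this length are mostly simple in large genus was shown in \cite{WX,DS}; we need a conditional version and prove it below. Deriving tail bounds from an exchangeable pair is in the spirit of \cite{Cha}.

\subsection{Outline of the Paper}

Section \ref{s:pre} collects basic estimates and constructs the resampling. Section \ref{s:main} states the self-improving estimate and deduces the theorems from it. Section \ref{s:exp} expands the Green's function under a twist, and Section \ref{s:err} shows that most twists are admissible. The self-improving estimate is proved in Section \ref{s:iter}.

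\subsection{Notation}

The letters $C,c$ denote positive constants depending only on $E_0$. \emph{The notations $A\lesssim B$ and $A=O(B)$ absorb logarithms}: they mean $|A|\le(\log g)^CB$. We fix $r$ as in Theorem \ref{t:local} and set
\[
R=100r,\quad R_j=100^jR\ \ (j=1,2,3),\quad \eps=e^{-R/2},\quad L=(\log g)^4,\quad \tau=e^{-(\log g)^3}.
\]
The constant $K$ is chosen last, so that $e^{-r/1000}$ beats all the logarithmic factors. Note that $e^{R_3}\le g^{1/100}$.

Hats denote lifts to $\bH$, and $\avg$ is an average with respect to area. For a kernel such as $G$ we write $G_y=G(\cdot,y)$. We identify $T^1X$ with $\Gamma\backslash\mathrm{PSL}_2(\mathbb R)$ and call its elements frames. The Liouville probability measure is $m$. The geodesic flow is $v\mapsto v_t=v\mathsf a_t$, the base point of $v_t$ is $v(t)$, and $v\mapsto v\mathsf n_\xi$ is the unstable horocycle flow.

\section{Preliminaries}\label{s:pre}

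\subsection{Typical Surfaces}

\begin{definition}
Let $\Omega$ be the set of surfaces with systole at least $1/\log g$ such that, for each $w\in\bH$, the elements of $\Gamma$ moving $w$ by at most $R_2$ lie in one cyclic subgroup. Let $n(X)$ be the proportion of the area where $\inj\le R_3$. With $c_0=1/500$, define
\[
W(X)=\one_\Omega(X)\exp\big(-L(1-\lambda_1/c_0)_+-e^{R_3}n(X)\big),\qquad \rd\bP_*=W\,\rd\bP .
\]
We call $X$ \emph{regular} if $W(X)\ge e^{-L/2}$. In that case $\lambda_1\ge c_0/2$ and $n(X)\lesssim e^{-R_3}$.
\end{definition}

\begin{proposition}\label{p:typ}
With probability $1-o(1)$, we have $W(X)\ge1/2$ for all $r$ simultaneously.
\end{proposition}

\begin{proof}
Each of the following holds with probability $1-o(1)$. The systole is at least $1/\log g$, and $\lambda_1\ge c_0$ \cite{Mir13}. The elements moving any given point by at most $\frac15\log g$ lie in a cyclic subgroup \cite{MT}. The set where $\inj\le\frac1{100}\log g$ has area at most $g^{3/5}$ \cite{Mon}.
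\end{proof}

Call $Z\subset\bH$ \emph{$S$-sparse} if each ball of radius $S$ contains $O(1)$ of its points. For $X\in\Omega$, every orbit of $\Gamma$ is $R_2/4$-sparse. Call the axis of an element of translation length at most $2R_1$ a \emph{short axis}. A ball of radius $R_2/4$ meets at most one short axis, so a $1$-net of the short axes is $R_2/4$-sparse as well.

\begin{lemma}\label{l:count}
Let $Z$ be $S$-sparse, and let $u,b\ge1$. On a circle of radius $u$, or a horocyclic arc of length $e^u$, the proportion of points within distance $b$ of $Z$ is $O(e^{2b-\min(u,S)})$.
\end{lemma}

\begin{proof}
The $b$-neighborhood of the curve lies in a ball of radius $u+b+C$. This ball is covered by $Ce^{b+(u-S)_+}$ balls of radius $S$. Each point of $Z$ accounts for length at most $Ce^b$.
\end{proof}

\subsection{Green's Function Estimates}

We work in the domain $\mathbf D=\{z:|z|\le E_1,\ \eta\ge e^R/(4g)\}$, where $E_1$ is large in terms of $E_0$. We use the following standard facts; see \cite[Chapter 1]{Iwa}. The kernel $P$ is radial and holomorphic in $\Re s>0$. As a function of the distance $d$, the sum $P+\frac1{2\pi}\log d$ is bounded near $d=0$, and
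\begin{equation}\label{e:P}
P=A\,e^{-sd}\big(1+O(e^{-d})\big)\quad(d\ge1),
\end{equation}
with $A=A(s)$ bounded. A \emph{solution} is a function annihilated by $\Delta-z$. Let $\varphi(x,y)$ be the radial solution with $\varphi(x,x)=1$. It is the average over the visual boundary of the $s$-th power of the Poisson kernel. It satisfies $|\varphi|\le1$ if $0\le\Re s\le1$, and $|\varphi|\le Ce^{-d/3}$ if $|\Re s-1/2|\le1/10$. For $\Re s\geq 1/2$ we have $|P\varphi|\le Cde^{-d}$ when $d\geq1$.

If $X\in\Omega$, the sum in \eqref{e:D} has $O(1)$ terms, so $(\Delta-z)D=O(\eps)$ in either variable, together with its derivatives. We use interior elliptic estimates on unit balls, without further comment, to pass from bounds on such approximate solutions to bounds on their derivatives. Let $|D|_2(w,y)$ be the largest size of a derivative of $D$ of order at most two on $B(w,1)\times B(y,1)$. Put
\[
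Q=\avg_xD(x,x).
\]
From now on $\delta\in[e^{-5r},e^{-r}]$.

\begin{lemma}\label{l:ward}
Let $X\in\Omega$, $z\in\mathbf D$ and $\|D\|\le\delta$. Then, for all $x,y\in X$:
\begin{enumerate}
\item[(a)] $\Im G(x,x)\lesssim1$ and $\avg_w|D|_2(w,y)\lesssim\eps$.
\item[(b)] There is a solution on $B(\hat x,4R)$ equal to $D_y+O(\eps)$ in $C^1(B(\hat x,3R))$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound holds because $\Im P$ is bounded. The Ward identity
\begin{equation}\label{e:ward}
\int_X|G(w,y)|^2\,\rd w=\frac{\Im G(y,y)}{\eta}
\end{equation}
and $\int_{\bH}|P^\sharp_y|^2\lesssim1$ give $\avg_w|D(w,y)|^2\lesssim1/(g\eta)\lesssim\eps^2$, uniformly in $y$. This proves (a). For (b), take $G_y-\sum P_{\hat y}$, summed over the $O(1)$ lifts of $y$ within $5R$ of $\hat x$.
\end{proof}

\subsection{Local Resampling}

We first choose the closed geodesic. Lipschitz norms below include the sup-norm.

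\begin{lemma}\label{l:equi}
There is a function $\varpi\ge0$, depending only on $g$ and supported in $|\ell-L|\le C\tau$, with the following properties. Let $\nu_X$ be the sum, over oriented closed geodesics $\gamma$ of length $\ell$, primitive or not, of $\varpi(\ell)$ times arclength on the orbit $\gamma\subset T^1X$.
\begin{enumerate}
\item[(a)] If $X\in\Omega$, the mass of $\nu_X$ is $O(g\tau^{-3})$.
\item[(b)] If $X$ is regular, $k\le3$ and $t_1<\dots<t_k\le t_1+0.9L$, then
\[
\int f(v_{t_1},\dots,v_{t_k})\,\rd\nu_X=\int f(v_{t_1},\dots,v_{t_k})\,\rd m+O(\tau\|f\|_{\rm Lip}).
\]
\item[(c)] If in (b) the first or last time is at least $L/10$ from the others, then on the right side the corresponding frame may be replaced by an independent frame with law $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_\tau\geq 0$ be a bump function of integral one on $\mathrm{PSL}_2(\mathbb R)$, supported within $\tau$ of the identity, bounded by $C\tau^{-3}$, and with Lipschitz norm at most $C\tau^{-4}$. Set
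\[
\mathcal K(u,u')=\mathrm{vol}(T^1X)\sum_{h\in\Gamma}f_\tau(u'^{-1}hu),\qquad\text{so that}\qquad\int\mathcal K(u,u')\,\rd m(u')=1 .
\]
For $X\in\Omega$ at most one term is nonzero. Suppose $\mathcal K(u,u_L)>0$, so that $hu=u\mathsf a_L\mathsf b$ with $\mathsf b$ in the support of $f_\tau$. By the closing lemma, $\mathsf a_L\mathsf b=\mathsf c\,\mathsf a_\ell\,\mathsf c^{-1}$, where $\mathsf c$ is a product of an upper and a lower unipotent matrix and $d(\mathsf c,1)+|\ell-L|\le C\tau$. The frame $v=u\mathsf c$ has period $\ell$, and $d(u_t,v_t)\le C\tau$ for $0\le t\le L$. In the coordinates $(v,\mathsf c)$, Haar measure is arclength in $v$ times a fixed measure $\rd\mathsf c$. Hence the image of $\mathcal K(u,u_L)\,\rd m(u)$ under $u\mapsto v$ is $\nu_X$, with $\varpi(\ell)=\int f_\tau(\mathsf a_{-L}\mathsf c\,\mathsf a_\ell\,\mathsf c^{-1})\,\rd\mathsf c$. This gives (a).

If $\lambda_1\ge c_0/2$, then every Lipschitz function $f$ of mean zero satisfies $|\int f(uh)\overline{f(u)}\,\rd m|\le C\|h\|^{-c}\|f\|_{\rm Lip}^2$, with absolute constants \cite{Rat,CHH}. So its average over a horocyclic arc of length $e^{L/20}$ has $L^2$ norm at most $Ce^{-cL}\|f\|_{\rm Lip}$.

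Consider now a function of at most four frames $u_{t_i}$, where the last time $t$ exceeds the others by $L/10$. Replace $u$ by $u\mathsf n_\xi$ and average over $0\le\xi\le e^{L/20-t}$. The earlier frames move by at most $Ce^{-L/20}$, while the last sweeps out a horocyclic arc of length $e^{L/20}$. Freeze the earlier frames on cells of diameter $\tau^{10}$ and use the $L^2$ bound on each cell. The last frame becomes independent, with an error of at most $C(\tau^{10}+g^3\tau^{-90}e^{-cL})$ times the Lipschitz norm. Together with time reversal, this proves (c).

For (b), take $t_1=0$ by flow invariance and apply the same argument to $f\cdot\mathcal K(u,u_L)$, whose Lipschitz norm is $O(g\tau^{-4}\|f\|_{\rm Lip})$.
\end{proof}

For a frame $v$, let $\hat\gamma$ be the geodesic through a lift of $v$. We use Fermi coordinates $(\rho,t)$, where $\rho$ is the signed distance to $\hat\gamma$ and $v(t)=(0,t)$. We also use the upper half-plane model in which $\hat\gamma$ is the unit semicircle, $v(0)=\ri$, and $\{\rho>0\}=\{|w|>1\}$.

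A \emph{configuration} is a tuple $(X,v,a,y)$, where $v$ lies on a closed geodesic $\gamma$ of length $\ell$ in the support of $\varpi$, $10\le a\le r+1$, and $y\in X$. It determines the point $x\in X$ with lift $\hat x=(-a,0)=\ri e^{-a}$, and the antipodal frame $v^*=v_{\ell/2}$.

If $\gamma$ is simple, cutting along it gives a surface $Y$ with boundary circles $\gamma_-$ and $\gamma_+$. Let $X'$ be obtained by gluing $\gamma_-(t)$ to $\gamma_+(t+\ell/2)$. We keep $v$ on $\gamma_-$ and $y$ in $Y$. Primes refer to this twisted configuration.

\begin{lemma}\label{l:exch}
On configurations with $\gamma$ simple, the twist is an involution preserving $\rd\bP(X)\,\rd\nu_X(v)\,\rd y$.
\end{lemma}

\begin{proof}
As in \cite{Mir07}, the pairs $(X,\gamma)$ of a given topological type form the quotient of Teichm\"uller space by the stabilizer of $\gamma$. Use Fenchel--Nielsen coordinates containing $\gamma$. By Wolpert's formula \cite{Wol}, the volume is Lebesgue measure in these coordinates. The twist adds $\ell/2$ to the twist coordinate of $\gamma$ and commutes with the stabilizer. Its square is a Dehn twist. It preserves $\ell$, arclength on $\gamma_-$, and area on $Y$.
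\end{proof}

An \emph{other lift} of $\gamma$ is a geodesic $h\hat\gamma$, where $h\in\Gamma$ is not a power of the translation by $\ell$ along $\hat\gamma$.

\begin{definition}\label{d:adm}
A configuration with $r\le a\le r+1$ is \emph{admissible} if $X,X'\in\Omega$ and:
\begin{enumerate}
\item[(A1)] no other lift of $\gamma$ meets $\{-10\le\rho\le3R\}$;
\item[(A2)] every lift of $x$ or $y$ in $\{|\rho|\le3R,\ |t|\le\ell/2\}$ lies in the half-plane $U=\{|w|\le e^{-r/4}\}$.
\end{enumerate}
A configuration with $a=10$ and $y=x$ is \emph{isolated} if $X,X'\in\Omega$ and no other lift of $\gamma$ meets $\{|\rho|\le4R\}$.
\end{definition}

In both cases $\gamma$ is simple, (A1) holds, and all lifts of $x,y$ in $\{|\rho|\le3R\}$ have $\rho\le-10$.

\begin{lemma}\label{l:inv}
The twist preserves admissibility and isolation. In either case it preserves $x$, the Fermi coordinates of the lifts of $x,y$ in $\{|\rho|\le3R\}$, and the geodesic arcs from $x$ to $y$ of length at most $3R$. Moreover $W(X')/W(X)=1+O(e^{-R/4})$.
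\end{lemma}

\begin{proof}
Cut $\bH$ along all lifts of $\gamma$, and let $\hat Y_\pm$ be the two pieces adjacent to $\hat\gamma$. The twist fixes $\hat Y_-$ and translates $\hat Y_+$. The conditions on other lifts concern only the boundaries of these pieces, so they are preserved.

By (A1), the strip $\{0<\rho\le3R\}$ lies in $\hat Y_+$, so it contains no lift of $x,y$ for either surface. Consider a point of $\{-3R\le\rho<0\}$ outside $\hat Y_-$. It is separated from $\hat\gamma$ by an other lift, which by (A1) has $\hat\gamma$ on its negative side. The point thus lies in the positive strip of that lift, and is not a lift of $x$ or $y$. So all the lifts in question lie in $\hat Y_-$. Similarly, an arc of length at most $3R$ meeting $\gamma$ has an endpoint in a positive strip, so it cannot join $x$ to $y$.

The $R_3$-neighborhood of $\gamma$ has area $O(e^{R_3})$, so $e^{R_3}|n(X')-n(X)|\lesssim e^{2R_3}/g$. It remains to treat $\lambda_1$. By (A1), the half-collar $\{0\le\rho\le R\}$ is embedded. Let $f$ be an eigenfunction with eigenvalue $\lambda\le c_0$. Put $\phi=e^{\min(\rho,R-\rho)/4}-1$ on the half-collar and $\phi=0$ elsewhere. The spectrum of a hyperbolic cylinder starts at $1/4$, so
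\[
\frac14\int\phi^2f^2\le\int|\nabla(\phi f)|^2=\int(\lambda\phi^2+|\nabla\phi|^2)f^2\le\int\Big(c_0\phi^2+\frac{\phi^2+1}8\Big)f^2 .
\]
Hence the squared $H^1$ norm of $f$ on $\{|\rho-R/2|\le1\}$ is at most $Ce^{-R/4}\|f\|_2^2$. The complements of the circle $\{\rho=R/2\}$ in $X$ and in $X'$ are isometric. If $\lambda_1(X)\le c_0$, cut off the first two eigenfunctions near this circle and use them as test functions on $X'$. This gives $\lambda_1(X')\le\lambda_1(X)+Ce^{-R/4}$. By symmetry, $\min(\lambda_1,c_0)$ changes by at most $Ce^{-R/4}$.
\end{proof}

\section{Main Estimate and Proofs of the Theorems}\label{s:main}

\subsection{The Self-Improving Estimate}

\begin{proposition}\label{p:main}
There are functions $\alpha,\beta$, holomorphic on $|s-1/2|\le1/10$ and independent of $g$, with $\beta(1/2)\ne0$, such that the following holds for any fixed $c_1>0$. Let $z\in\mathbf D$ and $\delta\in[e^{-5r},e^{-r}]$. Suppose $\bP_*(\|D\|>\delta)\le q$, and put $\theta=\delta e^{-r/20}$. Then, outside a set of $\bP_*$-measure at most $g^C(q+\tau)$:
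\begin{enumerate}
\item[(i)] if $|z-1/4|\ge c_1$, then $\|D\|\lesssim\theta$;
\item[(ii)] if $|z-1/4|\le1/100$, then $\|D\|\lesssim|Q|+\theta$ and $|\alpha Q+\beta Q^2|\lesssim\delta^2e^{-r/30}$.
\end{enumerate}
\end{proposition}

Note that $|z-1/4|=|s-1/2|^2$. The proof is given in Section \ref{s:iter}.

\subsection{Proof of Theorems \ref{t:deloc}, \ref{t:weyl} and \ref{t:local}}

\begin{proof}[Proof of Theorem \ref{t:local}]
Choose $c_1\le1/300$ so that, for $|z-1/4|\le3c_1$, the function $|\beta|$ is bounded below and $|\alpha|$ is within constant factors of $\omega(z)=|z-1/4|^{k/2}$. Here $k\geq0$ is the order of vanishing of $\alpha$ at $1/2$, and we take $\omega=0$ if $\alpha\equiv0$.

Fix $|E|\le E_0$. Let $z_j=E+\ri\eta_j$ with $\eta_j=(15/16)^j\eta_0$, stopping once $\eta_j\le e^R/g$. Let $B_j^-\subset B_j\subset B_j^+$ be the discs about $z_j$ with radii $\eta_j/8$, $\eta_j/4$ and $\eta_j/2$. Then $B_j^-\subset B_{j-1}$. Call $j$ an \emph{edge index} if $|z_j-1/4|\le2c_1$. Put $\delta_j=e^{-3r}$ if $j$ is an edge index with $\omega(z_j)\le e^{-4r}$, and $\delta_j=e^{-5r}$ otherwise. This sequence is nondecreasing.

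We show inductively that $\|D\|\le\delta_j$ on $B_j$ outside a set of $\bP_*$-measure $q_j$, where $q_0=0$ and $q_j\le g^C(q_{j-1}+\tau)$.

Take $\eta_0\geq1$ so large that $\Re s\ge2$ on $B_0$. There $G=\sum_hP(\cdot,h\,\cdot)$. For $X\in\Omega$ an orbit has $O(e^u)$ points in a ball of radius $u$, so $\|D\|\lesssim e^{-R}$. This is the case $j=0$.

Assume the claim for $j-1$. For $z\in B_j^+$, the resolvent identity and \eqref{e:ward} give
\[
|G(x,y;z)-G(x,y;z_j)|\le\eta_j\|G_x(z_j)\|_2\|G_y(z_j)\|_2\lesssim1 .
\]
Thus $\|D\|\lesssim1$ on $B_j^+$, while $\|D\|\le e^{-3r}$ on $B_j^-$. Since $D(x,y)$ is holomorphic in $z$, the three circles theorem gives $\|D\|\le e^{-r}$ on $B_j$.

Suppose now that $\|D\|\le\delta$ on $B_j$, with $\delta_j<\delta\le e^{-r}$. Apply Proposition \ref{p:main} on a $g^{-3}$-net of $B_j$. By Cauchy's estimate its conclusions extend to all of $B_j$. We claim that $\delta$ improves to $\delta e^{-r/200}$. This is clear unless $j$ is an edge index, and then it suffices to show $|Q|<\delta e^{-r/100}$ on $B_j$.

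Suppose this fails at some point. Wherever $|Q|\ge\delta e^{-3r/200}$, part (ii) gives $|\alpha+\beta Q|\lesssim e^{-r/300}|Q|$. At all such points, $|Q|$ is therefore within constant factors of $\omega(z_j)$. If $\delta_j=e^{-3r}$, this contradicts $\omega(z_j)\le e^{-4r}$. If $\delta_j=e^{-5r}$, it forces $\delta\ge ce^{-4r}$, so that $|Q(z_j)|\le e^{-5r}<\delta e^{-3r/200}$. By continuity, $|Q|$ then takes both values $\delta e^{-3r/200}$ and $\delta e^{-r/100}$ on $B_j$. They cannot both be comparable to $\omega(z_j)$.

After at most $800$ improvements we reach $\delta_j$, which completes the induction. There are at most $C\log g$ indices, so $q_j\le\tau e^{C(\log g)^2}\le\tau^{1/2}$. A union bound over $r$ and a $g^{-1}$-net of energies $E$, together with Proposition \ref{p:typ}, finishes the proof.
\end{proof}

In the next two proofs, the exponents of the logarithms may depend on $K$.

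\begin{proof}[Proof of Theorem \ref{t:deloc}]
Take $r=\lceil K\log\log g\rceil$ and $\eta=e^R/g$. If $\psi$ is a normalized eigenfunction with eigenvalue $\lambda\le E_0$, then Theorem \ref{t:local} and \eqref{e:D} give
\[
|\psi(x)|^2\le\eta\,\Im G(x,x;\lambda+\ri\eta)\lesssim\eta\lesssim 1/g.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weyl}]
Let $\mu_X$ be the eigenvalue counting measure divided by the area. Let $\mu_{\bH}$ have density $\frac1{4\pi}\tanh(\pi\sqrt{\lambda-1/4})$ on $[1/4,\infty)$. Their Poisson integrals are $\avg_x\Im G(x,x)$ and $\Im P(x,x)$. Apply Theorem \ref{t:local} with $E_0+2$ in place of $E_0$, and take $\eta=e^R/g$. Since $n(X)\lesssim e^{-R_3}$, the two Poisson integrals differ by $O(e^{-r})$ at $E+\ri\eta$ for $|E|\le E_0+2$.

In particular both measures give mass $O(\eta)$ to intervals of length $\eta$ in that range. Taking $z=\ri$ shows that both integrate $(1+\lambda^2)^{-1}$ to $O(1)$. Smoothing $\one_I$ by the Poisson kernel therefore changes its integral against either measure by $O(\eta)$. We obtain
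\[
|\mu_X(I)-\mu_{\bH}(I)|\lesssim e^{-r}|I|+e^{100r}/g .
\]
Now choose $r=\lceil\max\{K\log\log g,\ 10^{-11}\log(1+g|I|)\}\rceil$.
\end{proof}

\section{Expansions of Green's Function Differences}\label{s:exp}

For functions near $\hat\gamma$, or near $\gamma$, define the antisymmetric pairing
\[
\pr fu=\int_{\{\rho=0\}}(f\,\partial_\rho u-u\,\partial_\rho f)\,\rd t .
\]
We write $\pr fu_1$ for the same flux through $\{\rho=1\}$. A function supported in $|t|<\ell/2$ is also regarded as a function near $\gamma$. Let $T$ be the shift of $t$ by $\ell/2$ near $\gamma$. It is an involution and preserves the pairing.

For any frame $v$, set
\[
p=P^\sharp_{\hat x},\qquad H=\pr p{D_y},\qquad B_v(f_1,f_2)=\pr{f_2}{\pr{f_1}D}.
\]
In $B_v$, both variables of $D$ are written in the Fermi coordinates of $v$, and the inner pairing acts on the first. Let $B^\varphi$ be the same bilinear form with $\varphi$ in place of $D$. Near $\hat\gamma$ the function $p$ is $O(e^{-a/2})$ and is supported in $|t|\le R+1$.

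\subsection{Spherical Means}

\begin{lemma}\label{l:mean}
Let $X\in\Omega$ and $\|D\|\le\delta$, and put $c(a)=\frac2\pi\arctan e^{-a}$.
\begin{enumerate}
\item[(a)] The average of $H$ over the circle of frames $v$ with given $\hat x$ and $a$ is $c(a)D(x,y)+O(\eps)$.
\item[(b)] If $\Re s\le1$, and $f_1,f_2$ are $O(1)$ in $C^1$ and supported in $|t|\le R+1$, then
\[
\int B_v(f_1,f_2)\,\rd m(v)=Q\,B^\varphi(f_1,f_2)+O(\eps).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be the solution from Lemma \ref{l:ward}(b). Its average over rotations about $\hat x$ is $u(\hat x)\varphi_{\hat x}$. The radial Wronskian $P\varphi'-\varphi P'$ equals $1/(2\pi\sinh d)$. Hence $\pr{P_{\hat x}}{\varphi_{\hat x}}$ is the visual angle of $\hat\gamma$ from $\hat x$ divided by $2\pi$, which is $c(a)$. The cutoff in $p$ changes this by $O(e^{-R})$, and (a) follows.

Taking $y=x$ and averaging over $x$, we see in the same way that the mean of $D$ over pairs at distance $d\le3R$ is $Q\varphi(d)+O(\eps)$. This gives (b).
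\end{proof}

\subsection{A Woodbury Identity for the Twist}

The next identity plays the role of the Woodbury formula in \cite[Section 4.2]{HMY}. Near $\gamma\subset X'$ we use the Fermi coordinates inherited from $\gamma_-$.

\begin{lemma}\label{l:wood}
If $\gamma$ is simple and $w,y$ lie in the interior of $Y$, then
\begin{equation}\label{e:wood}
G'(w,y)-G(w,y)=\pr{G'_w}{(T-1)G_y}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Green's formula on $Y$ to $G'_w$ and $G_y$. The circle $\gamma_-$ contributes $-\pr{G'_w}{G_y}$. On $\gamma_+$ the Cauchy data are $TG'_w$ and $G_y$, so it contributes $\pr{TG'_w}{G_y}$. For $w=y$ the identity holds by continuity.
\end{proof}

We expand \eqref{e:wood} around $P$. The leading terms vanish for a simple reason. If $w_1,w_2\in\{\rho\le-1/2\}$, then $P_{w_1}$ and $P_{w_2}$ are square integrable solutions on $\{\rho>0\}$, so $\pr{P_{w_1}}{P_{w_2}}=0$. By \eqref{e:P},
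\begin{equation}\label{e:same}
\pr{P^\sharp_{w_1}}{P^\sharp_{w_2}}=O(\eps).
\end{equation}
The same holds for $\pr\cdot\cdot_1$ when $w_1,w_2\in\{\rho\le1/2\}$, and after differentiating in $w_2$.

Near $\gamma$, write $G_y=p_y+D_y$, where $p_y$ is the sum of $P^\sharp_{\hat y}$ over the lifts of $y$. Define $p_x$ likewise. The off-diagonal terms will be bounded by
\[
J=\sum_{|t|,|t'|\le2R}\big(|D|_2(v^*(t),v(t'))+|D|_2(v^*(t),y)\big),
\]
where $t,t'$ are integers.

To describe the reflected term, we use the half-plane model. There $\Pi(w)=e^a\Im w$ is the Poisson kernel, normalized at $\hat x$, of the endpoint of the ray from $\hat x$ through $v(0)$. Put
\begin{gather*}
\mathsf e(w)=\chi(|t|-R)\big(\Im w/|w|^2\big)^s,\qquad F(v)=B_v(\mathsf e,\mathsf e),\\
b=\sum_{\hat y}\chi(d(\hat x,\hat y)-2R)\,\chi(\log\Pi(\hat y)-r)\,\Pi(\hat y)^s,\qquad b_1=\sum_{\hat y}\chi(d(\hat x,\hat y)-2R)\,\Pi(\hat y)^{1/2}.
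\end{gather*}
The sums $b,b_1$ depend only on $x$, $y$ and the direction of the ray. They do not depend on $a$. For $X\in\Omega$, the average of $b_1$ over directions is $O(1)$, and
\begin{equation}\label{e:b}
|e^{-2sa}b|\lesssim e^{-r}\min(b_1,e^{r/2})\qquad(r\le a\le r+1).
\end{equation}

\begin{lemma}\label{l:expand}
Suppose $\|D\|,\|D'\|\le\delta$. If the configuration is admissible or isolated, then $Q'=Q+O(\eps)$ and, with $h'=\pr{Tp}{D'}$,
\begin{equation}\label{e:H1}
H=B'_{v^*}(p,p_y)+\pr{h'}{(1-T)D_y}+O(J'+\eps).
\end{equation}
If it is admissible, then moreover
\begin{gather}
D'(x,y)=D(x,y)+O(\delta e^{-r/8}),\label{e:stab}\\
H=A^2e^{-2sa}\,b\,F'(v^*)+O\big(\delta e^{-5r/4}b_1+\delta^2e^{-r/2}+J'+\eps\big).\label{e:H2}
\end{gather}
\end{lemma}

\begin{proof}
If $w$ is farther than $2R$ from $\gamma$, then \eqref{e:wood} reads $D'(w,w)-D(w,w)=\pr{D'_w}{(T-1)D_w}$. By Lemma \ref{l:ward}(a), the average of this over $w$ is $O(\eps)$. The remaining points make up a proportion $O(e^{2R}/g)$. So $Q'=Q+O(\eps)$.

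By Lemma \ref{l:inv}, the functions $p_x,p_y$ are the same for $X$ and $X'$. They are sums over $O(1)$ sources per period, all on the negative side, and $T$ keeps the sources on that side. By \eqref{e:same}, every pairing of $p$, $Tp$ or $p_x$ with $p_y$ or $Tp_y$ is $O(\eps)$.

Now pair \eqref{e:wood} with $p$ in the variable $w$, along $\{\rho=1\}$. A point $(1,t)$ of $X$ has coordinates $(1,t+\ell/2)$ in $X'$. For approximate solutions, moving the curve back to $\{\rho=0\}$ costs $O(\eps)$. The left side therefore becomes
\[
\pr{Tp}{D'_y}-\pr p{D_y}+O(\eps).
\]
The right side becomes $\pr h{(T-1)G_y}$, where $h(w')=\pr{Tp}{G'_{w'}}_1$ for $w'$ with $|\rho|\le1/2$. By (A1), all lifts of $w'$ within $2R$ of $\hat\gamma$ lie in $\{\rho\le1/2\}$. So \eqref{e:same} gives $h=h'+O(\eps)$ in $C^1$. Altogether,
\[
H=\pr{Tp}{D'_y}+\pr{h'}{p_y}+\pr{Tp_y}{h'}+\pr{h'}{(1-T)D_y}+O(\eps).
\]
Since $p_y$ is supported in $|t|\le R+4$, the first two terms are $O(J')$. The third is $B'_{v^*}(p,p_y)$. This proves \eqref{e:H1}.

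Assume now that the configuration is admissible. The half-plane $U$ is at distance $r/4$ from $\hat\gamma$, so $p_x,p_y=O(e^{-r/8})$. By Lemma \ref{l:inv}, the sums in \eqref{e:D} at $(x,y)$ agree for $X$ and $X'$. Hence
\[
D'(x,y)-D(x,y)=\pr{p_x+D'_x}{(T-1)(p_y+D_y)}=O(\eps+\delta e^{-r/8}+\delta^2),
\]
which is \eqref{e:stab}.

For $\hat y\in U$ and $w$ within distance $2$ of $\hat\gamma$, the formula $\cosh d=1+|w-\hat y|^2/(2\Im w\Im\hat y)$ and \eqref{e:P} give
\[
P(w,\hat y)=A\,(\Im\hat y)^s\big(\Im w/|w|^2\big)^s\big(1+O(e^{-r/4})\big).
\]
By (A2), the lifts occurring in $b$ lie in $U$, so their second cutoff equals one. The lifts contributing to $p_y$ in $|t|\le\ell/2$ lie within $2R$ of $\hat x$. Thus, in $C^1$ near $\gamma$,
\[
p=Ae^{-sa}\mathsf e+O(e^{-3r/4}),\qquad p_y=Ae^{-sa}b\,\mathsf e+O(e^{-3r/4}b_1+\eps).
\]
Insert these in \eqref{e:H1} and use $h'=O(\delta e^{-r/2})$ to obtain \eqref{e:H2}.
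\end{proof}

\section{Bounds on Error Terms}\label{s:err}

We show that inadmissible twists are rare, even conditionally on a point $x$ lying near a short geodesic.

\begin{proposition}\label{p:adm}
Let $X$ be regular, let $y\in X$, and let $\Psi:X\to[0,1]$ have Lipschitz norm at most $g^C$. Then
\[
\int_r^{r+1}\!\!\int\Psi(x)\,\one(\text{not admissible})\,\rd\nu_X\,\rd a\lesssim e^{-3r/4}\avg\Psi+g^{C'}\tau .
\]
For $a=10$ and $y=x$, we have $\nu_X(\text{not isolated})\lesssim e^{-R}$.
\end{proposition}

\begin{proof}
We cover the bad set by $O(1)$ events. Each involves the frames at time $0$ and at no more than two further times, taken from a $1$-net of $\mathbb R/\ell\mathbb Z$. After enlarging by one the distances that define an event, we can majorize it by a $g^C$-Lipschitz function. Three points on the circle leave a gap of at least $\ell/3$, so Lemma \ref{l:equi} lets us compute with $m$. The times then become real numbers whose differences are at least their circular distances.

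Under $m$ the point $x$ is uniform, so it suffices to bound conditional probabilities given $\hat x$. The direction from $\hat x$ to $v(0)$ is uniform. Given $a$, the point $v(t)$ is uniform on a circle about $\hat x$ of radius at least $|t|$. Recall that a half-plane at distance $u$ has visual angle at most $4e^{-u}$.

\emph{Step 1: condition (A2).} There are $O(1)$ lifts of $x,y$ within $2R_1$ of $\hat x$. The complement of $U$ is a half-plane at distance $a-r/4$, so each of them lies outside $U$ with probability $O(e^{-3r/4})$. Any further lift in the region of (A2) is within $3R+1$ of some $v(t)$ with $|t|\ge R_1$. By Lemma \ref{l:count}, this has probability $O(e^{6R-R_1})$.

\emph{Step 2: condition (A1).} Suppose an other lift $h\hat\gamma$ meets $\{-10\le\rho\le3R\}$. We may arrange that $d(v(t),hv(t'))\le3R$, with $|t|\le\ell/2$ and $|t-t'|\le\ell/2$.

First let $|t-t'|\le R_1$. Then $h$ moves $v(t)$ by at most $2R_1$. Its axis is short and, by the systole bound, passes within $2R_1$ of $v(t)$. Let $u$ be the distance from this axis to the half-plane $\bH_+=\{\rho\ge0\}$, and let $\ell_h\ge1/\log g$ be the translation length. If $u\ge u_0:=\log\log g+20$, then $\bH_+$ and $h\bH_+$ are disjoint, and the right-angled hexagon formula gives
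\[
\cosh d(\bH_+,h\bH_+)=\sinh^2u\,(\cosh\ell_h-1)-1>\cosh10 .
\]
This contradicts the choice of $h$, so $u<u_0$.

For $|t|\ge R_2/10$, Lemma \ref{l:count} shows that a short axis passes within $2R_1$ of $v(t)$ with probability $O(e^{4R_1-R_2/10})$. For $|t|\le R_2/10$, the axis is the unique short axis meeting $B(\hat x,R_2/4)$. Since $u<u_0$, one of its endpoints lies behind the perpendicular to our ray at distance $a-u_0$. This has probability $O(e^{-r})$.

Now let $|t-t'|\ge R_1$. We bound the probability that $v(t)$ and $v(t')$ are within $3R+C$ in $X$. By symmetry assume $t'\ge|t|$, and put $t_+=\max(t,0)$, so that $t'-t_+\ge R_1/2-C$. Move $v$ along the flow for a uniform time in $[0,1]$. Since $a$ is also uniform, the resulting frame has density $O(e^{-r})$ on the frames over $B(\hat x,r+2)$, a set of volume $O(e^r)$. By invariance of Haar measure, it suffices to bound, for any fixed frame $v$, the proportion of $\xi\in[0,1]$ for which the event holds at $v\mathsf n_\xi$.

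As $\xi$ ranges over an interval of length $e^{-t_+}$, the point at time $t$ moves a bounded distance. The point at time $t'$ sweeps out a horocyclic arc of length $e^{t'-t_+}$. Lemma \ref{l:count}, applied to the orbit of the first point, bounds the proportion by $O(e^{6R-R_1/2})$.

\emph{Step 3: the far half of $\gamma$.} Call a time $t$ \emph{clean} if $\inj(v(t))\ge R_3/2$ and no other lift of $\gamma$ meets $B(v(t),2R_2)$. We claim that all $t\in[\ell/4,3\ell/4]$ are clean, except with conditional probability $O(e^{-R})$.

By Lemma \ref{l:equi}(c), the frame $v_t$ is uniform and independent of $v$. So the first requirement fails with probability $O(n(X))$. If only the second fails, then $v(t')$ is within $2R_2$ of $v(t)$ in $X$ for some $t'$ with $R_3/2\le|t'-t|\le\ell/2$.

If $|t'-t|\ge L/8$, then $v_t$ is independent of the pair $(v,v_{t'})$, and the probability is $O(e^{2R_2}/g)$. Otherwise the pair $(v_t,v_{t'})$ is independent of $v$. Condition on $v(t)$, whose orbit is $R_3/3$-sparse. Lemma \ref{l:count} then gives the bound $O(e^{4R_2-R_3/3})$. This proves the claim.

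Without conditioning, the same argument shows that all times are clean outside a set of $\nu_X$-measure $O(e^{-R})$.

\emph{Step 4: the twisted surface lies in $\Omega$.} Suppose that $\gamma$ is simple and all $t\in[\ell/4,3\ell/4]$ are clean. At each point of $\gamma\subset X'$, at least one of the two sides comes from a clean time of $X$.

A closed geodesic of $X'$ of length at most $R_2$ crossing $\gamma$ would produce other lifts within $R_2$ on both sides of the crossing. This is impossible. So all such geodesics lie in $Y$, and the systole bound persists.

Suppose two elements of $\Gamma'$ with distinct axes move a point $w$ by at most $R_2$. Both axes pass within $0.6R_2$ of $w$, and neither crosses a lift of $\gamma$. If they lie in the same lift of a component of $Y$, project $w$ onto this convex set. The projection is equivariant and does not increase displacements, which contradicts $X\in\Omega$. Otherwise a segment of length at most $1.2R_2$ joining the axes crosses a lift of $\gamma$. On the clean side of the crossing there is then a closed geodesic of length at most $R_2$ within distance $2R_2$. This contradicts the bound $\inj\ge R_3/2$. Hence $X'\in\Omega$.

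Steps 1--4 give the first assertion. Steps 3 and 4 give the second.
\end{proof}

\section{Proof of the Self-Improving Estimate}\label{s:iter}

Fix $z,\delta,q,\theta$ as in Proposition \ref{p:main}. Call a quantity \emph{negligible} if it is at most $g^C(q+\tau)$ in modulus, and write $\doteq$ for equality up to a negligible error. Let $\cE$ be the set of regular surfaces with $\|D\|\le\delta$.

For a real random variable $Z$ and a threshold $\vartheta\geq1/g$, put $\Phi=\exp(-L(1-Z/\vartheta)_+)$. If $|Z|\le g$, then $Z\Phi\ge\frac\vartheta2\Phi-2ge^{-L/2}$, and $\Phi=1$ where $Z\geq\vartheta$. So for a measure of mass at most one,
\begin{equation}\label{e:stein}
\int Z\Phi\le\frac\vartheta4\int\Phi+\text{negligible}\quad\Longrightarrow\quad\{Z\ge\vartheta\}\text{ has negligible measure.}
\end{equation}
One twist changes $\Phi$ by a factor close to one, so \eqref{e:stein} accumulates the gain from many successive resamplings.

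\subsection{The Entrywise Estimate}

Let $\varrho(a)=e^a\varrho_0(a-r)$, where $\varrho_0$ is a function on $[0,1]$ with $|\varrho_0|\le C$ and $\int\varrho_0=\pi/2$. Then $\int\varrho(a)c(a)\,\rd a=1+O(e^{-2r})$.

In case (i), the functions $1$ and $e^{-(2s-1)a}$ are linearly independent, uniformly in $s$. We choose $\varrho_0$ so that $\int\varrho(a)e^{-2sa}\,\rd a=0$, and we set $\mu=0$. In case (ii), we take $\varrho_0=\pi/2$ and set
\[
\mu=Q\,A^2B^\varphi(\mathsf e,\mathsf e)\int\varrho(a)e^{-2sa}\,\rd a=O(|Q|).
\]
Let $\bar b(x,y)$ be the average of $b$ over directions. It depends only on the lengths of the arcs from $x$ to $y$ of length at most $2R+1$. In case (ii) we have $\bar b=O(1)$. Moreover, if $\inj(x)>r$ and $d$ is the distance from $x$ to $y$, then
\begin{equation}\label{e:bbar}
\bar b(x,y)=\varphi(d)+O(e^{-r/3}).
\end{equation}
Indeed, the cutoffs are inactive for a lift within distance $r$, and each farther lift contributes $O(e^{-r/3})$.

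\begin{lemma}\label{l:entry}
Outside a set of negligible $\bP_*$-measure, $\|D-\mu\bar b\|\le3\theta$.
\end{lemma}

\begin{proof}
Fix $\zeta\in\{\pm1,\pm\ri\}$. Let $Z=\Re\,\zeta(D-\mu\bar b)(x,y)$, and define $\Phi$ with $\vartheta=\theta$. Put
\[
M=\int_{\cE}\avg_{x,y}\Phi\;\rd\bP_*,\qquad\bfE[f]=\int\!\!\int\!\!\int_r^{r+1}\avg_yf\;\rd a\,\rd\nu_X\,\rd\bP_* .
\]
On $\cE$, the functions $\Phi,H,F,b,b_1,J$ are $g^C$-Lipschitz in the frames. Thus Lemma \ref{l:equi} lets us treat $v$ and $v^*$ as independent with law $m$, up to negligible errors. With Lemma \ref{l:ward}(a), this gives
\begin{equation}\label{e:aux}
\bfE[\one_\cE(1+b_1)\Phi]\doteq O(M),\qquad\bfE[\one_\cE J\Phi]\doteq O(\eps M).
\end{equation}

Let $\cA$ be the set of admissible configurations with $X,X'\in\cE$. It is invariant under the twist. By Lemma \ref{l:equi}, $\bfE[\one_{\cE^c}]$ is negligible; for irregular surfaces, use $g\tau^{-3}e^{-L/2}\le\tau$. By Lemmas \ref{l:exch} and \ref{l:inv}, the admissible configurations with $X'\notin\cE$ also have negligible measure. Proposition \ref{p:adm} therefore gives
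\begin{equation}\label{e:bad}
\bfE[(\one_\cE-\one_\cA)\Phi]\doteq O(e^{-3r/4}M).
\end{equation}

We start from Lemma \ref{l:mean}(a). Then we restrict to $\cA$, using \eqref{e:bad} and $|\varrho H|\lesssim\delta e^{r/2}$. Finally we twist, using Lemma \ref{l:exch}:
\begin{align*}
\int_\cE\avg_{x,y}D\Phi\;\rd\bP_*&\doteq\bfE[\one_\cE\,\varrho H\Phi]+O(\delta e^{-2r}M)\\
&\doteq\bfE[\one_\cA\,\varrho H\Phi]+O(\delta e^{-r/4}M)\\
&=\bfE\Big[\one_\cA\,\varrho H'\Phi'\,\frac{W(X')}{W(X)}\Big]+O(\delta e^{-r/4}M).
\end{align*}
On $\cA$, the twist preserves $b$, $b_1$ and $\bar b$. By Lemma \ref{l:expand}, $|Z'-Z|\lesssim\delta e^{-r/8}$. Together with Lemma \ref{l:inv}, this yields
\[
\Phi'\,W(X')=\Phi\,W(X)\big(1+O(e^{-3r/40})\big).
\]
Apply \eqref{e:H2} with $X$ and $X'$ exchanged. It gives
\[
\varrho H'=V+O\big(\delta e^{-r/4}b_1+\delta e^{-r/2}+e^r(J+\eps)\big),\qquad V=A^2\varrho(a)e^{-2sa}\,b\,F(v^*).
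\]
By \eqref{e:b}, $|V|\lesssim\delta\min(b_1,e^{r/2})$. Using \eqref{e:aux}, and then \eqref{e:bad} to return from $\cA$ to $\cE$, we get
\[
\int_\cE\avg_{x,y}D\Phi\;\rd\bP_*\doteq\bfE[\one_\cE V\Phi]+O(\delta e^{-3r/40}M).
\]
In the main term, $v^*$ is independent of $x$, of the direction and of $a$, while $b$ does not depend on $a$. So
\[
\bfE[\one_\cE V\Phi]\doteq A^2\int\varrho(a)e^{-2sa}\,\rd a\int_\cE\Big(\int F\,\rd m\Big)\avg_{x,y}\bar b\,\Phi\;\rd\bP_*=\int_\cE\avg_{x,y}\mu\bar b\,\Phi\;\rd\bP_*+O(\eps M).
\]
In case (i) the integral over $a$ vanishes, and in case (ii) we used Lemma \ref{l:mean}(b).

We have shown that $\int_\cE\avg Z\Phi\,\rd\bP_*\doteq O(\theta e^{-r/40}M)$. By \eqref{e:stein}, the triples $(X,x,y)$ with $X\in\cE$ and $Z\ge\theta$ have negligible measure. Since $Z$ is $g^C$-Lipschitz in $(x,y)$, we have $\sup Z\le2\theta$ outside a negligible set of surfaces. The four choices of $\zeta$ give the lemma.
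\end{proof}

This proves part (i) of Proposition \ref{p:main}, and the first bound in part (ii).

\subsection{The Self-Consistent Equation at the Edge}

Let $|s-1/2|\le1/10$. From now on $a=10$ and $y=x$. Define
\[
h_0(w)=\pr{P_{\hat x}}{\varphi_w},\qquad\alpha=c(10)-\pr{P_{\hat x}}{h_0},\qquad\beta=\pr{h_0}{\varphi_{\hat x}}.
\]
Near $\hat\gamma$, the functions $P_{\hat x}$, $\varphi_{\hat x}$ and $h_0$ are at most $Ce^{-|t|/3}$, as are their derivatives. So $\alpha$ and $\beta$ are holomorphic. They do not depend on $g$.

\begin{lemma}\label{l:beta}
$\beta(1/2)<0$.
\end{lemma}

\begin{proof}
For $\xi\in\partial\bH$, let $\Pi_\xi$ be the Poisson kernel normalized at $\hat x$, and let $\rd\xi$ be the visual probability measure. Let $I_\pm$ be the boundary arcs of $\{\pm\rho>0\}$. For $\Re s>1/2$, apply Green's formula on the half-plane not adjacent to $\xi$. It shows that $\pr{P_{\hat x}}{\Pi_\xi^s}$ equals $1$ for $\xi\in I_+$ and $0$ for $\xi\in I_-$. By continuity the same holds at $s=1/2$.

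At $s=1/2$ we have $\varphi(w,w')=\int\Pi_\xi^{1/2}(w)\Pi_\xi^{1/2}(w')\,\rd\xi$. Hence $h_0=\int_{I_+}\Pi_\xi^{1/2}\,\rd\xi$. By antisymmetry,
\[
\beta(1/2)=\int_{I_+}\int_{I_-}\pr{\Pi_\xi^{1/2}}{\Pi_{\xi'}^{1/2}}\,\rd\xi'\,\rd\xi .
\]
All these integrals converge absolutely, since $|\nabla\Pi_\xi^{1/2}|=\frac12\Pi_\xi^{1/2}$.

Move $\xi$ to $\infty$ and $\xi'$ to $0$. Up to positive factors, the two functions become $\sqrt{\Im w}$ and $\sqrt{\Im w}/|w|$. Their pairing is the outward flux of $-\sin(\arg w)\nabla\log|w|$ through a semicircle enclosing $0$. This flux is $-\int_0^\pi\sin u\,\rd u=-2$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p:main}]
Let $\cE_1\subset\cE$ be the set on which Lemma \ref{l:entry} holds. Its complement is negligible. On $\cE_1$, averaging along the diagonal and using \eqref{e:bbar} gives $\mu=Q+O(\theta)$. Therefore
\begin{equation}\label{e:struct}
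D(w,w')=Q\,\varphi(d(w,w'))+O(\theta)\qquad\text{whenever }\inj(w)>r .
\end{equation}

Let $\cA_1$ be the set of isolated configurations with $X,X'\in\cE_1$. On $\cA_1$ the collar of width $2R$ about $\gamma$ is embedded, so \eqref{e:struct} applies near $\gamma$ on both surfaces. Also $p_y=p$ and $Q'=Q+O(\eps)$. Viewing $h_0$ and $\varphi_{\hat x}$ as functions on $|t|\le\ell/2$, we obtain
\[
h'=Q\,Th_0+O(\theta),\qquad D_x=Q\,\varphi_{\hat x}+O(\theta).
\]
The pairing $\pr{Th_0}{\varphi_{\hat x}}$ is $O(e^{-L/10})$. So \eqref{e:H1}, with $X$ and $X'$ exchanged, becomes
\begin{equation}\label{e:H3}
H'=B_{v^*}(p,p)-\beta Q^2+O(\delta\theta+J).
\end{equation}

Now put $Z=\Re\,\zeta(\alpha Q+\beta Q^2)$, and define $\Phi$ with $\vartheta=\delta^2e^{-r/30}\geq e^{-11r}$. Let $M=\int_{\cE_1}\Phi\,\rd\bP_*$, and let $\bfE$ denote integration against $\rd\nu_X\,\rd\bP_*$. Since $Q'=Q+O(\eps)$, on $\cA_1$ we have
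\[
\Phi'W(X')=\Phi W(X)\big(1+O(e^{-R/4})\big).
\]
As before, $\bfE[\one_{\cE_1}J\Phi]\doteq O(\eps M)$. The second part of Proposition \ref{p:adm} gives $\bfE[(\one_{\cE_1}-\one_{\cA_1})\Phi]\doteq O(e^{-R}M)$. Note also that $e^{-R/4}\le\delta\theta$. Using Lemma \ref{l:mean}(a), then the twist and \eqref{e:H3}, and finally Lemma \ref{l:mean}(b), we find
\begin{align*}
\int_{\cE_1}c(10)\,Q\,\Phi\,\rd\bP_*&\doteq\bfE[\one_{\cA_1}H\Phi]+O(\eps M)\\
&\doteq\bfE\big[\one_{\cE_1}\big(B_{v^*}(p,p)-\beta Q^2\big)\Phi\big]+O(\delta\theta M)\\
&\doteq\int_{\cE_1}\big(\pr{P_{\hat x}}{h_0}\,Q-\beta Q^2\big)\Phi\,\rd\bP_*+O(\delta\theta M).
\end{align*}
Thus $\int_{\cE_1}Z\Phi\,\rd\bP_*\doteq O(\delta\theta M)$, and $\delta\theta=\vartheta e^{-r/60}$. By \eqref{e:stein} and the four choices of $\zeta$, we conclude that $|\alpha Q+\beta Q^2|\le2\vartheta$ outside a negligible set.
\end{proof}

\end{document}
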